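\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}

\begin{document}

\title{Approximate subgroups of semihyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Helfgott--Lindenstrauss conjecture with polynomial bounds for finite dimensional semihyperbolic groups with bounded torsion. This covers all hierarchically hyperbolic, Helly and systolic groups and all biautomatic groups of finite virtual cohomological dimension, and it determines which of their subgroups satisfy a product theorem.
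\end{abstract}

\maketitle

\section{Introduction and Results}

A finite subset $A$ of a group $\Gamma$ is a \emph{$K$-approximate subgroup} if $1\in A=A^{-1}$ and the product set $A^2$ is covered by at most $K$ left translates of $A$. The notion is due to Tao \cite{Tao}, who showed that any finite set with small doubling is controlled by an approximate subgroup, with polynomial losses.

Helfgott and Lindenstrauss conjectured that such a set $A$ is covered by a number of cosets of a finite-by-nilpotent subgroup that depends only on $K$. Breuillard, Green and Tao \cite{BGT12} proved this with no explicit bound, and quantitative forms are the subject of the recent preprints \cite{Q1,Q2}. For a product theorem of the type $|U^3|\geq c|U|^{1+\epsilon}$, as in \cite{Hel}, one wants a bound that is polynomial in $K$. An example of Eberhard shows that no single polynomial works for all groups (see \cite{BGT13}), which leaves the following problem.

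\begin{ques}\label{ques}
For which groups does the Helfgott--Lindenstrauss conjecture hold with a polynomial bound?
\end{ques}

Polynomial bounds are known for linear groups (\cite{BGT11,PS}). They also follow from product set estimates in free groups (\cite{Raz,Saf}), limit groups (\cite{But}) and hyperbolic groups (\cite{DS}). There are related estimates for mapping class groups (\cite{Kerr}) and for certain groups acting on products of hyperbolic spaces (\cite{WY}). These results use either algebraic geometry or actions on hyperbolic spaces. We treat nonpositive curvature in the coarse sense of Alonso and Bridson \cite{AB}, where neither tool need be available.

\begin{defn}
A finitely generated group $\Gamma$ is \emph{semihyperbolic} if it has a bounded equivariant quasi-geodesic bicombing (see Section \ref{sec:simplices}). We call $\Gamma$ \emph{finite dimensional} if it has finite asymptotic dimension, or if it acts with finite stabilizers on a contractible simplicial complex of finite dimension. It has \emph{bounded torsion} if the orders of its finite subgroups are bounded.
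\end{defn}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finite dimensional semihyperbolic group with bounded torsion. There is a constant $C$ such that every $K$-approximate subgroup of $\Gamma$ is covered by at most $(2K)^C$ left cosets of an abelian subgroup.
\end{thm}

\begin{remark}
If $\Gamma$ acts on a complex as above, then bounded torsion is automatic. Indeed, $\Gamma$ is of type $FP_\infty$ (\cite{AB}) and has finite rational cohomological dimension, so \cite[Section 5]{Kro} applies.
\end{remark}

\begin{example}
The hypotheses hold for the following groups.
\begin{enumerate}
\item Biautomatic groups of finite virtual cohomological dimension (\cite{AB}).
\item Hierarchically hyperbolic groups (\cite{HHP,BHS}).
\item Helly groups (\cite{CCGHO}), including Garside groups and Artin groups of type FC (\cite{HO}).
\item Systolic groups (\cite{JS}).
\item CAT(0) groups (\cite{AB,Ont}).
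\end{enumerate}
\end{example}

For a nonempty finite set $U\subset\Gamma$, let $m(U)$ be the least number of left cosets of a single abelian subgroup that cover $U$.

\begin{cor}\label{cor:doubling}
For $\Gamma$ as in Theorem \ref{thm:main}, there are $c,\epsilon>0$ such that $|U^2|\geq c\,m(U)^{\epsilon}|U|$ for every nonempty finite $U\subset\Gamma$.
\end{cor}

Recall that $P$ \emph{commensurates} a subgroup $H\leq P$ if $H\cap g^{-1}Hg$ has finite index in $H$ for all $g\in P$. The next theorem is a triple product version of the dichotomy asked for in \cite{Kerr}.

\begin{thm}\label{thm:dichotomy}
For $\Gamma$ as in Theorem \ref{thm:main}, there are $c,\epsilon>0$ with the following property. Let $P\leq\Gamma$ be finitely generated.
\begin{enumerate}
\item If $P$ commensurates no infinite finitely generated abelian subgroup, then $|U^3|\geq c|U|^{1+\epsilon}$ for every finite generating set $U$ of $P$.
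\item Otherwise $P$ has arbitrarily large finite generating sets $U$ for which $|U^3|/|U|$ stays bounded.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:main} fills orbits of $A$ with straight simplices. By Gromov's overlap theorem, many of these simplices pass near one point. An element that moves the vertices of a simplex only a little does the same on the whole simplex, and this confines its conjugates to smaller and smaller subgroups. We assume neither convexity of the bicombing nor any splitting of centers, so much of the work lies in carrying this out modulo a central subgroup. The pigeonhole argument on translated tuples is taken from Croot and Sisask \cite{CS}, and coarse dimension from Hrushovski \cite{Hru}. Lemma \ref{lem:comm} adapts the nearest neighbor argument of Solymosi \cite{Sol}.

\section{Straight Simplices and Approximate Groups}

Throughout, $\Gamma$ is as in Theorem \ref{thm:main}, $d$ is a left invariant word metric, and $F$ bounds the orders of finite subgroups. We write $x^g=g^{-1}xg$ and $x^S=\{x^s:s\in S\}$. For a set $U$ and a subgroup $E$, we denote by $[U:E]$ the number of left cosets of $E$ that meet $U$.

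\subsection{Straight simplices}\label{sec:simplices}
The bicombing consists of paths $\gamma_{x,y}:\N\to\Gamma$ for $x,y\in\Gamma$. For some constant $c\geq1$ they satisfy $\gamma_{gx,gy}=g\gamma_{x,y}$, $\gamma_{x,y}(0)=x$, $\gamma_{x,y}(t)=y$ for $t\geq c\,d(x,y)+c$, and
\begin{equation}\label{eq:fellow}
d\big(\gamma_{x,y}(t),\gamma_{x',y'}(t')\big)\leq c\big(d(x,x')+d(y,y')+|t-t'|\big).
\end{equation}
As in Thurston's geodesic straightening, we define simplices by coning. Put $\sigma(x_0)=\{x_0\}$ and
\[
\sigma(x_0,\dots,x_k)=\{\gamma_{x_0,p}(t): p\in\sigma(x_1,\dots,x_k),\ t\in\N\}.
\]
These sets are finite and depend equivariantly on the vertices. For $\mathbf g=(g_0,\dots,g_k)$ we write $\sigma(\mathbf g y)=\sigma(g_0y,\dots,g_ky)$.

\begin{lem}\label{lem:simplex}
For each $k$ there is a constant $c_k$ with the following properties.
\begin{enumerate}
\item If $g\in\Gamma$ moves each $x_i$ by at most $\tau$, then it moves each point of $\sigma(x_0,\dots,x_k)$ by at most $c_k\tau$.
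\item If $\diam\{x_0,\dots,x_k\}\leq\tau$ and $\tau\geq1$, then $\sigma(x_0,\dots,x_k)$ is the image of $(\N\cap[0,c_k\tau])^k$ under a $c_k$-Lipschitz map.
\end{enumerate}
\end{lem}

\begin{proof}
Both statements follow from \eqref{eq:fellow} by induction on $k$. For (1), use $g\gamma_{x_0,p}(t)=\gamma_{gx_0,gp}(t)$. For (2), every $p\in\sigma(x_1,\dots,x_k)$ is within $O(\tau)$ of $x_0$, so only times $t=O(\tau)$ are needed.
\end{proof}

\subsection{Overlap}
Finite dimensionality enters only through the next lemma. We fix the integer $n$ that it provides.

\begin{lem}\label{lem:projection}
There is $n\geq1$ such that for each $r$ there is $D$ with the following property. Let $\Lambda$ be a finite simplicial complex of dimension at most $n$, and let $f$ map its vertices to $\Gamma$, with adjacent vertices sent at most $r$ apart. Then there is a continuous map $\pi:\Lambda\to\R^n$ such that, whenever two simplices have intersecting $\pi$-images, $f$ sends all their vertices within $D$ of each other.
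\end{lem}

\begin{proof}
A finite $k$-dimensional complex embeds in $\R^{2k+1}$. We take $n=2k+1$, where $k$ is the dimension in the hypothesis, and map $\Lambda$ to such a complex.

Suppose that $\Gamma$ has asymptotic dimension $k$. Cover $\Gamma$ by uniformly bounded sets so that any set of diameter at most $r$ meets at most $k+1$ of them. Send each vertex $w$ of $\Lambda$ to a member of the cover containing $f(w)$. This defines a simplicial map with image of dimension at most $k$. Two simplices with intersecting images have vertices assigned to the same member, as required.

Suppose instead that $\Gamma$ acts with finite stabilizers on a contractible $k$-dimensional complex $Y$. Form the $\Delta$-complex whose $j$-cells, for $j\leq n$, are the tuples in $\Gamma^{j+1}$ of diameter at most $r$. The action on it is free, so it maps equivariantly to $Y$. After we order the vertices, $f$ maps $\Lambda$ to this $\Delta$-complex, and hence to a finite subcomplex of $Y$. The cells with first vertex $1$ land in a fixed finite subcomplex $Y_0$. Only finitely many $g$ satisfy $gY_0\cap Y_0\neq\emptyset$, and this gives $D$.
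\end{proof}

Gromov's overlap theorem (\cite{Gro}, see also \cite{DKW}) says that for any continuous map from the $n$-skeleton of a simplex to $\R^n$, some point lies in the images of a fraction of the $n$-faces that is bounded below in terms of $n$.

\begin{lem}\label{lem:overlap}
There are constants $D,c_*>0$ such that for every nonempty finite $U\subset\Gamma$ and every $y\in\Gamma$, some $z\in\Gamma$ lies within $D$ of $\sigma(\mathbf vy)$ for at least $c_*|U|^{n+1}$ tuples $\mathbf v\in U^{n+1}$.
\end{lem}

\begin{proof}
We may assume $|U|>n$. Order $U$, and let $\Delta$ be the $n$-skeleton of the simplex with vertex set $U$. Choose an integer $t_0$ by which all the finitely many paths used in the sets $\sigma(\mathbf vy)$ and their faces have reached their endpoints. Define $f:\Delta\to\Gamma$ inductively by $f(v)=vy$ at the vertices and
\[
f\big((1-\lambda)v_0+\lambda p\big)=\gamma_{v_0y,f(p)}(\lfloor\lambda t_0\rfloor),\qquad 0\leq\lambda\leq1,
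\]
where $v_0$ is the first vertex of a face and $p$ lies in the opposite face. These definitions agree on common faces, and $f$ sends the face $\mathbf v$ into $\sigma(\mathbf vy)$.

On each face $f$ is constant near $v_0$. By \eqref{eq:fellow} and induction, every point of a face has a neighborhood in that face whose image has diameter at most $r=r(n,c)$. So Lemma \ref{lem:projection} applies to a fine subdivision $\Lambda$ of $\Delta$. Apply the overlap theorem to $\pi$, and let $z$ be the value of $f$ at a vertex of a simplex of $\Lambda$ whose image contains the overlap point.
\end{proof}

\subsection{Height of a subgroup}
For $Q\leq\Gamma$, let $\hgt(Q)$ be the largest $k$ for which there is a coarse embedding $\N^k\to\Gamma$ with image in $Q$.

\begin{lem}\label{lem:height}
Every subgroup has height at most $n$. In particular, abelian subgroups have rank at most $n$. Moreover, let $P\leq\Gamma$ have center $Z$, and let $Q\leq P$ be finitely generated with infinite image in $P/Z$. Then $\hgt(C_\Gamma(P)Q)>\hgt(C_\Gamma(P))$.
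\end{lem}

\begin{proof}
Given a coarse embedding of $\N^{n+1}$, apply Lemma \ref{lem:projection} to the boundary of $[0,k]^{n+1}$, with each unit cube triangulated. By the Borsuk--Ulam theorem, two antipodal points have the same $\pi$-image. This is impossible for large $k$.

For the last statement, let $\phi:\N^k\to C_\Gamma(P)$ be a coarse embedding. Lift a geodesic ray of $Q/(Q\cap Z)$ to an edge path $(q_j)$ in a Cayley graph of $Q$, and put $\psi(x,j)=\phi(x)q_j$. Then
\[
\psi(x,j)^{-1}\psi(x',j')=\phi(x)^{-1}\phi(x')\cdot q_j^{-1}q_{j'},
\]
so $\psi$ is Lipschitz. If this element lies in a given finite set, then projecting to $C_\Gamma(P)Q/C_\Gamma(P)=Q/(Q\cap Z)$ bounds $|j-j'|$. This in turn bounds $|x-x'|$.
\end{proof}

\subsection{Centers}
The stable length $\ell(g)=\lim d(1,g^k)/k$ is invariant under conjugation. Finitely generated abelian subgroups $H\leq\Gamma$ are quasi-isometrically embedded (\cite[III.$\Gamma$.4.10]{BH}), so $\ell$ induces a norm on $H\otimes\R$.

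Let $P\leq\Gamma$ have center $Z$. Since torsion is bounded, $P$ has a largest finite normal subgroup $T$. We denote by $Z^+$ the preimage in $P$ of the center of $P/T$. For an abelian subgroup $H\leq P$ we put
\[
H^\circ=\{x\in H: x^k\in Z\text{ for some }k\geq1\}.
\]

\begin{lem}\label{lem:center}
With this notation the following hold.
\begin{enumerate}
\item A conjugacy class of $P$ has at most $F$ elements in any coset of $Z$, and at most $F$ elements in any coset of $H^\circ$ in $H$.
\item Let $Q\leq P$ be finitely generated with finite image in $P/Z$. Its torsion elements form a finite subgroup $Q_0$, and elements of $Q$ that are conjugate in $P$ agree modulo $Q_0$. In particular, any $F+1$ distinct conjugate elements generate a subgroup with infinite image in $P/Z$.
\item The index of $Z$ in $Z^+$ is bounded in terms of $F$ and $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $x^h=xz$ with $z\in Z$. Then $xz^k$ is conjugate to $x$, so $k\ell(z)\leq2\ell(x)$ for all $k$. Hence $z$ has finite order. If $x,x^h\in H$ agree modulo $H^\circ$, the same argument applied to a power of $x$ shows that $x^{-1}x^h$ has finite order. An abelian subgroup has at most $F$ such elements.

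(2) By Schur's theorem $[Q,Q]$ is finite. So $Q_0$ is a finite subgroup and $Q/Q_0$ is free abelian. Two conjugate elements of $Q$ have the same central $k$-th power for some $k\geq1$, so they agree in $Q/Q_0$.

(3) Let $z\in Z^+$. Then $z_1=z^{F!}$ centralizes $T$, and $z_1^g\in z_1T$ for all $g\in P$. So $z_1^{F!}\in Z$. A finitely generated $Q\leq Z^+$ has finite commutator subgroup, so it is an extension of a finite group by a free abelian group of rank at most $n$. Therefore $Q\cap Z$ has index at most $F(F!)^{2n}$ in $Q$.
\end{proof}

\subsection{Coarse dimension}
Let $A$ be a $K$-approximate subgroup and $E$ a subgroup. The set $A^k$ is covered by $K^{k-1}$ left translates of $A$, and $xA\cap E\subset e(A^2\cap E)$ for any $e\in xA\cap E$. So $A^k\cap E$ is covered by $K^{k-1}$ left translates of $A^2\cap E$ by elements of $E$. In particular $A^2\cap E$ is a $K^3$-approximate subgroup. We also have
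\begin{equation}\label{eq:index}
[A^k:E]\leq K^{k-1}[A:E],\qquad |A|\leq[A:E]\,|A^2\cap E|\leq K^2|A|.
\end{equation}

Now fix a nonprincipal ultrafilter on $\N$. Let $A=(A_i)$ be a sequence of $K_i$-approximate subgroups, and let $N=(N_i)\to\infty$ satisfy $K=N^{o(1)}$. An \emph{internal} element, number, set or subgroup is a sequence of such objects. Statements about internal objects, including finiteness and finite generation, are meant for almost all $i$. Limits are taken along the ultrafilter. An estimate with error $N^{o(1)}$ that holds for every internal value of a parameter is uniform in that parameter, because we may choose a nearly worst value for each $i$.

Let $G=\bigcup_{k\in\N}A^k$, a subgroup of the ultrapower of $\Gamma$. A \emph{$\sigma$-subgroup} is a subgroup of $G$ that is a countable union of internal sets. By a diagonal argument, any internal subset of such a union lies in finitely many of its terms. \emph{Apart from $\sigma$-subgroups, all objects in the proof of Theorem \ref{thm:main} are internal.}

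For a nonempty set $S\subset G$ and a subgroup $E$, put
\[
\codim S=\lim\frac{\log(|A|/|S|)}{\log N},\qquad \codim E=\lim\frac{\log[A:E]}{\log N}.
\]
Both numbers lie in $[0,\infty]$. The covering statements above and \eqref{eq:index} give the following rules, which we use freely.
\begin{itemize}
\item $\codim(A^2\cap E)=\codim E=\codim E^g$ for $g\in G$.
\item $\codim(E\cap E')\leq\codim E+\codim E'$.
\item If $S$ lies in one left or right coset of $E$, then $\codim S\geq\codim E$.
\item If $E'\leq E$, then $[A:E']\leq[A:E]\,[A^2\cap E:E']$.
\end{itemize}

\section{Proofs of Theorems}

Suppose that Theorem \ref{thm:main} fails. Then there is a sequence of $K_i$-approximate subgroups $A_i$ with $\log m(A_i)/\log(2K_i)\to\infty$. By Lemma \ref{lem:height}, we may assume that $\hgt(C_\Gamma(A_i))$ is constant and as large as possible among such sequences. The conclusion of the theorem then holds, with a single constant $C$, for all approximate subgroups whose centralizer has larger height.

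We take $N=m(A)$ and $P=(\langle A_i\rangle)$. We define $Z$, $T$ and $Z^+$ from $P$ as above, and write $C(\cdot)$ for centralizers in $P$. By the choice of $N$, every abelian subgroup has codimension at least $1$.

\subsection{Centralizers}

\begin{lem}\label{lem:induction}
Let $Q\leq P$ be finitely generated with infinite image in $P/Z$. Let $E\leq P$ be a subgroup such that $A^2\cap E$ centralizes $Q$. Then there is a finitely generated abelian $L\leq E$ with $[A^k\cap E:L]=N^{o(1)}$ for every fixed $k$. In particular $\codim C(Q)\geq1$.
\end{lem}

\begin{proof}
The centralizer of $A^2\cap E$ contains $C_\Gamma(P)Q$, so it has larger height by Lemma \ref{lem:height}. Thus $A^2\cap E$ is covered by $(2K^3)^C=N^{o(1)}$ cosets of an abelian subgroup $L$. This remains true when $L$ is replaced by $\langle A^4\cap E\cap L\rangle$, and it implies the bound for each $k$. Finally, $\codim E=\codim L\geq1$.
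\end{proof}

Put $\kappa_0=1/(F+1)$.

\begin{lem}\label{lem:class}
If $a\in P\setminus Z^+$, then $\codim C(a)\geq\kappa_0$. Consequently, if $S\subset G$ and $a^S$ lies in one coset of $Z^+$, then $\codim S\geq\kappa_0$.
\end{lem}

\begin{proof}
Suppose that $\codim C(a)<\kappa_0$. By Lemma \ref{lem:induction}, any $F+1$ conjugates of $a$ by elements of $G$ generate a subgroup with finite image in $P/Z$. By Lemma \ref{lem:center}(2), $a$ has at most $F$ such conjugates. They are permuted by $A$, so they form the whole class of $a$ in $P$, and they generate a normal subgroup $Q$. Its torsion subgroup lies in $T$, and the conjugates of $a$ agree modulo it. Hence $a\in Z^+$.

The second statement follows, since a coset of $Z^+$ contains boundedly many conjugates of $a$ by Lemma \ref{lem:center}(1) and (3).
\end{proof}

\begin{lem}\label{lem:comm}
Let $H\leq P$ be finitely generated and abelian. If its commensurator $P_1$ in $P$ has codimension less than $1$, then $[A^k\cap H:H^\circ]=N^{o(1)}$ for every fixed $k$.
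\end{lem}

\begin{proof}
It is enough to treat $k=2$. Suppose that $[A^2\cap H:H^\circ]\geq N^\theta$ for some $\theta>0$. Let $M$ be the group of elements of $P_1$ that centralize a finite index subgroup of $H$. It contains $H$ and is normal in $P_1$. The finite set $A^2\cap M$ centralizes a positive power of an element of $H\setminus H^\circ$. So Lemma \ref{lem:induction} gives a finitely generated abelian $L\leq M$ with
\[
J:=[A^6\cap M:L]=N^{o(1)}.
\]
Some coset of $L$ contains $N^\theta/J$ elements of $A^2\cap H$ that are distinct modulo $H^\circ$. Hence $[A^4\cap L:L^\circ]\geq N^\theta/J$, and so $[A^2\cap L:L^\circ]>J$.

For $x\in L$ put
\[
\|x\|=\inf\{\ell(x^jz)/j: j\geq1,\ z\in L\cap Z\}.
\]
This is the quotient norm on $(L/L^\circ)\otimes\R$. Since $z$ is central, $\|x^h\|=\|x\|$ whenever $h\in P$ and $x,x^h\in L$. Choose representatives in $A^2\cap L$ of $J+1$ cosets of $L^\circ$ with the smallest possible norms, and let $\tau>0$ be the largest of these norms. Then at most $J$ cosets meeting $A^2\cap L$ have norm less than $\tau$.

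Cover $A^8$ by $K^7$ translates of $A$, and cover the ball of radius $2\tau$ by $O_n(1)$ sets of diameter less than $\tau$. If $x,x'\in L$ lie in the same translate and the same set, then $x^{-1}x'\in A^2\cap L$ has norm less than $\tau$. It follows that
\[
B=\{x\in A^8\cap L:\|x\|\leq2\tau\}\quad\text{satisfies}\quad [B:L^\circ]=N^{o(1)}.
\]

Let $h\in A^2\cap P_1$. The $h$-conjugates of our $J+1$ representatives lie in $A^6\cap M$, so two of them lie in the same coset of $L$. The quotient of these two representatives is an element $x_h\in B\setminus L^\circ$ with $x_h^h\in B$. The cosets $x_hL^\circ$ and $x_h^hL^\circ$ are therefore constant on a set $S$ of elements $h$ with $\codim S=\codim P_1<1$.

Fix $h_0\in S$ and put $x=x_{h_0}$. Choose $j\geq1$ such that all $j$-th powers in $L^\circ$ are central in $P$. Then $(x^j)^h\in(x^j)^{h_0}Z$ for all $h\in S$. By Lemma \ref{lem:center}(1), $\codim C(x^j)<1$. Since $x^j$ has infinite order modulo $Z$, this contradicts Lemma \ref{lem:induction}.
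\end{proof}

\begin{prop}\label{prop:finite}
The center $Z$ has finite codimension.
\end{prop}

\begin{proof}
There is an abelian subgroup $H$ with $[A:H]=N$, and we may assume $H=\langle A^2\cap H\rangle$. As long as some $h\in A$ makes the rank of $H\cap H^h$ smaller than that of $H$, replace $H$ by $H\cap H^h$. After at most $n$ steps, $P$ commensurates $H$ and $\codim H\leq2^n$. By Lemma \ref{lem:comm}, $H^\circ$ has the same codimension, so we may assume $H=H^\circ$. Then $\bar H=H/(H\cap Z^+)$ is a finite abelian group with at most $r=n+F$ generators. Let $X$ be the image of $A^2\cap H$ in $\bar H$. By Lemma \ref{lem:center}(3), it suffices to show that $|X|\leq N^{O(1)}$.

For $s\in A$, the set $A^2\cap H$ meets at most $[A^4:H]$ cosets of $H_s=\{x\in H:x^s\in H\}$. The homomorphism $x\mapsto x^{-1}x^s$ from $H_s$ to $H$ has torsion values, because each $x$ has a central power. So $C_H(s)$ has index at most $F$ in $H_s$. For $\mathbf s\in A^r$, let $\bar C_j$ be the image of $C_H(s_1,\dots,s_j)$ in $\bar H$, with $\bar C_0=\bar H$. We have shown that $X$ meets at most $N^{O(1)}$ cosets of $\bar C_r$.

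Fix a prime $p$, and choose $s_1,\dots,s_r\in A$ independently and uniformly. The elements of $\bar C_j$ killed by $p$ form a decreasing sequence of vector spaces of dimension at most $r$. By Lemma \ref{lem:class}, a given nontrivial element of $\bar C_{j-1}$ lies in $\bar C_j$ with probability at most $N^{-\kappa_0/2}$. So, with probability at least $1/2$, the dimension drops at every step until it is zero, and $p$ does not divide $|\bar C_r|$.

Regard $\bar H$ as the product of its Sylow subgroups. For each $\mathbf s$, project onto the factors whose primes do not divide $|\bar C_r|$. This kills $\bar C_r$, so the image of $X$ has at most $N^{O(1)}$ elements. Every factor is retained by at least half of these projections. Shearer's inequality (\cite{CGFS}) then bounds $|X|$ by the square of the size of its largest projection.
\end{proof}

Put $\kappa=\kappa_0/(2^{n+1}(F+2))$.

\begin{prop}\label{prop:escape}
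Let $a\in G\setminus Z^+$ and $b\in P\setminus Z^+$. If $S\subset G$ and $a^S$ lies in one left coset of $C(b)$, then $\codim S\geq\kappa$.
\end{prop}

\begin{proof}
Suppose that $\theta=\codim S<\kappa$. By Lemma \ref{lem:class}, the elements $s_jbs_j^{-1}$ are distinct for at least half of the tuples $(s,s_0,\dots,s_F)\in S^{F+2}$. Among these tuples, fix the most frequent value $(h_j)$ of $(s^{-1}s_j)$. We obtain a set $S_1$ of codimension at most $(F+2)\theta$ with $S_1h_j\subset S$ for all $j$, and the elements $h_jbh_j^{-1}$ are distinct. They generate a subgroup $Q$ with infinite image in $P/Z$, and $a^{S_1}$ lies in one left coset of $C(Q)$. By Lemma \ref{lem:induction}, we may shrink $S_1$ without changing its codimension so that $a^{S_1}$ lies in one left coset of a finitely generated abelian group $H$.

By Lemma \ref{lem:class}, at least half of the pairs $(s,s')\in S_1\times S_1$ satisfy $(a^s)^{-1}a^{s'}\notin Z^+$. Let $h$ be the most frequent value of $s's^{-1}$ among them, and put $e=a^{-1}a^h$. Then $e\in G\setminus Z^+$, and $e^{S_2}\subset H$ for a set $S_2$ of codimension at most $2(F+2)\theta$.

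For $s,s'\in S_2$ and $g=s^{-1}s'$, we have $e^s\in H\cap gHg^{-1}$. If $g$ commensurates $H$ for at least half of the pairs, then the commensurator of $H$ has codimension at most $\codim S_2$. If not, take the most frequent $g$ that does not commensurate $H$. Replace $H$ by $H\cap gHg^{-1}$ and $S_2$ by $S_2\cap S_2g^{-1}$. This lowers the rank of $H$ and at most doubles $\codim S_2$.

After at most $n$ replacements, $e^{S_2}\subset H$, and both $S_2$ and the commensurator of $H$ have codimension less than $\kappa_0$. Lemmas \ref{lem:comm} and \ref{lem:center}(1) give $|e^{S_2}|=N^{o(1)}$. Hence $\codim C(e)<\kappa_0$, contrary to Lemma \ref{lem:class}.
\end{proof}

\subsection{Choosing a scale}
For a $\sigma$-subgroup $W$, define
\[
\dim W=\sup_{U\subset W}\ \lim\frac{\log[U:Z]}{\log N}.
\]
This is finite by Proposition \ref{prop:finite}. For a point $y$ and a number $\tau\geq1$, we denote by $W(y,\tau)$ the $\sigma$-subgroup of all $g\in W$ with $d(gy,y)=O(\tau)$.

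\begin{prop}\label{prop:scale}
Let $W$ be a $\sigma$-subgroup containing $Z\cap G$, and let $0<2\eta<\dim W$. There are a point $y$ and a number $\tau\geq1$ with the following properties.
\begin{enumerate}
\item Every set $B\subset W$ can be colored with at most $N^{2\eta}$ colors so that, if $b,b'$ have the same color, then $b^{-1}b'\in eZ$ for some $e\in W$ with $d(ey,y)\leq4\tau$.
\item If $y'$ is within $D$ of $\sigma(\mathbf gy)$ for some $\mathbf g\in G^{n+1}$, then $\dim W(y',\tau)\leq\dim W-\eta/4$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $q=3n+6$, $\delta=\eta/(4q)$ and $R=\log\log N$. The set $A^2\cap Z\subset W$ has finite codimension. So we can choose $V\subset W$ whose codimension is within $\delta/2$ of the infimum over all subsets of $W$. After enlarging $V$, we also have $[V:Z]\geq N^{\dim W-\delta}$. Then $|VU|\leq N^\delta|V|$ for every $U\subset W$. Define
\begin{align*}
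\alpha(y,\tau)&=\max\{[E:Z]: E\subset V,\ \diam(Ey)\leq\tau\},\\
\beta(y,\tau)&=\max\{|Y|: Y\subset A^2\cap Z,\ \diam(Yy)\leq\tau\}.
\end{align*}
We first claim that every $U\subset W$ with $\diam(Uy)\leq\tau$ satisfies
\begin{equation}\label{eq:transfer}
[U:Z]\leq N^\delta\alpha(y,\tau),\qquad |U|\leq N^{2\delta}\alpha(y,\tau)\beta(y,\tau).
\end{equation}
Let $U_0\subset U$ contain one element from each coset of $Z$ that meets $U$. We have $\sum_x|V\cap xU_0|=|V||U_0|$, where $x$ runs over $VU_0^{-1}$. So some $V\cap xU_0$ has at least $N^{-\delta}|U_0|$ elements, which gives the first inequality. The part of $U$ in any one coset of $Z$ is covered by $N^{o(1)}$ left translates of $A^2\cap Z$, which gives the second.

Call $y$ \emph{$\tau$-admissible} if $\alpha(y,\tau)\geq N^{-\eta}[V:Z]$. Let $\mu(\tau)$ be the maximum of $\alpha(y,\tau)\beta(y,\tau)$ over the $\tau$-admissible points, and zero if there are none. For each index $i$, the function $\mu$ is nondecreasing, and it is positive and constant for large $\tau$. So there is a least $\tau\in\{1,R,R^2,\dots\}$ with
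\begin{equation}\label{eq:regular}
\mu(\tau)>0\quad\text{and}\quad\mu(R\tau)\leq N^\delta\mu(\tau).
\end{equation}
Let $y$ attain $\mu(\tau)$, and write $\alpha=\alpha(y,\tau)$ and $\beta=\beta(y,\tau)$. After translating the extremal sets, we get $E\subset W$ and $Y\subset Z\cap G$ whose elements move $y$ by at most $\tau$. Here $|Y|=\beta$, and $E$ consists of $\alpha$ elements that are distinct modulo $Z$. Since $\alpha$ is at least a positive power of $N$ and balls in $\Gamma$ grow at most exponentially, $\tau$ is at least a constant multiple of $\log N$. In particular $\tau':=\tau/R^q\geq R$.

Next we show that
\begin{equation}\label{eq:drop}
\alpha\leq N^{-\eta/2}[V:Z].
\end{equation}
Let $U=EY$, so that $|U|=\mu(\tau)$. The elements of $UU$ move $y$ by at most $4\tau$. So \eqref{eq:transfer} and \eqref{eq:regular} give $|UU|\leq N^{2\delta}\mu(R\tau)\leq N^{3\delta}|U|$. Apply Lemma \ref{lem:overlap} to $U$ and $y$, obtaining a point $z$ and a set $\mathcal V$ of at least $c_*|U|^{n+1}$ tuples. The map $(u,\mathbf v)\mapsto u\mathbf v$ on $U\times\mathcal V$ takes at most $|UU|^{n+1}$ values. Hence some value $\mathbf g$ occurs for at least $c_*N^{-3(n+1)\delta}|U|$ elements $u$. For each of them, $uz$ is within $D$ of $\sigma(\mathbf gy)$.

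The vertices of this simplex are within $4\tau$ of $y$. By Lemma \ref{lem:simplex}(2), its $D$-neighborhood is covered by $R^{O(1)}=N^{o(1)}$ sets of diameter at most $\tau'$. So there is $U'\subset U$ with
\[
|U'|\geq N^{-(3n+4)\delta}|U|,\qquad \diam(U'z)\leq\tau'.
\]
Since $[U':Z]\geq|U'|/\beta$, \eqref{eq:transfer} yields
\[
\alpha(z,\tau')\geq N^{-q\delta}\alpha,\qquad \alpha(z,\tau')\beta(z,\tau')\geq N^{-q\delta}\mu(\tau).
\]
If \eqref{eq:drop} failed, then $z$ would be $\tau'$-admissible, and so $\mu(\tau)\leq N^{q\delta}\mu(\tau/R^q)$. One of the $q$ scales $\tau/R,\dots,\tau/R^q$ would then satisfy \eqref{eq:regular}. This contradicts the choice of $\tau$ and proves \eqref{eq:drop}.

For (1), take a maximal $X\subset B$ such that the sets $xEZ$, $x\in X$, are disjoint. Then $|X|\leq[BE:Z]/\alpha\leq N^{2\eta}$. Each $b\in B$ lies in some $xEE^{-1}Z$, and we give it such an $x$ as its color.

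For (2), the elements of $Y$ are central in $P$, so they move every $g_jy$ by at most $\tau$. By Lemma \ref{lem:simplex}(1), they move $y'$ by $O(\tau)$. Thus $\beta(y',R\tau)\geq\beta$. If $y'$ is $R\tau$-admissible, then
\[
\alpha(y',R\tau)\leq\mu(R\tau)/\beta\leq N^\delta\alpha\leq N^{\delta-\eta/2}[V:Z].
\]
If it is not admissible, the last bound holds by definition. Now \eqref{eq:transfer} gives $[U:Z]\leq N^{2\delta-\eta/2}[V:Z]$ for every $U\subset W(y',\tau)$, which proves (2).
\end{proof}

\subsection{Descent}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a $\sigma$-subgroup $W\supset Z\cap G$ \emph{large} if there are $a\in G\setminus Z^+$ and $S\subset G$ with $\codim S=0$ and $a^S\subset W$. Since $\codim Z^+=\codim Z\geq1$, the set $A$ is not contained in $Z^+$, so $G$ is large. By Lemma \ref{lem:class}, every large $W$ has $\dim W\geq\kappa_0$. Put $\eta=\kappa/(4(n+1))$. From any large $W$ we will construct a large $W'$ with $\dim W'\leq\dim W-\eta/4$. As $\dim G$ is finite, this is a contradiction.

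Let $W$, $a$ and $S$ be given, and take $y$ and $\tau$ from Proposition \ref{prop:scale}. Lemma \ref{lem:overlap}, applied to $S$ and $y$, gives a point $z$ and a set $\mathcal V$ of at least $c_*|S|^{n+1}$ tuples. By Cauchy--Schwarz, the equation $s^{-1}\mathbf v=t^{-1}\mathbf g$ has at least
\[
\frac{(|S||\mathcal V|)^2}{|S^{-1}S|^{n+1}}=N^{-o(1)}|S|^{n+3}
\]
solutions with $s,t\in S$ and $\mathbf v,\mathbf g\in\mathcal V$. So we can fix $\mathbf g$ for which
\[
\mathcal R=\{(s,t)\in S\times S: st^{-1}\mathbf g\in\mathcal V\}
\]
has density $N^{-o(1)}$. By Cauchy--Schwarz again, there is $s_0$ such that the pairs $(s,t)\in\mathcal R$ with $(s_0,t)\in\mathcal R$ still have density $N^{-o(1)}$. For each such pair, join $u=st^{-1}$ to $t$. This defines a bipartite graph between $SS^{-1}$ and $S$ of density $\rho=N^{-o(1)}$. With $y'=s_0^{-1}z$, every edge $(u,t)$ satisfies
\begin{equation}\label{eq:edge}
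ut\in S,\qquad ug_0,\dots,ug_n\in S,\qquad d\big(ty',\sigma(\mathbf gy)\big)\leq D.
\end{equation}

Color $a^S$ as in Proposition \ref{prop:scale}(1), and label each non-isolated vertex $u$ by the colors of $a^{ug_0},\dots,a^{ug_n}$. There are at most $N^{2(n+1)\eta}=N^{\kappa/2}$ labels. Label classes with edge density less than $\rho/4$ carry at most a quarter of the edges. The same is true of classes with fewer than $\rho N^{-\kappa/2}|SS^{-1}|/4$ elements. So some class $U$ has edge density at least $\rho/4$ and $\codim U\leq\kappa/2$.

Call a triple $(u_0,u_1,u_2)$ in $U$ \emph{good} if it has at least $\frac12(\rho/4)^3|S|$ common neighbors. By H\"older's inequality, a fraction at least $\frac12(\rho/4)^3$ of all triples are good. For a triple put
\[
a_1=(a^{u_0})^{-1}a^{u_1},\qquad a_2=(a^{u_0})^{-1}a^{u_2},\qquad a'=a_1^{-1}a_2^{-1}a_1a_2.
\]
We claim that $a'\notin Z^+$ for some good triple. By Lemma \ref{lem:class}, the fraction of triples with $a_1\in Z^+$ is at most $N^{-\kappa_0/2}$. So we can fix $u_0,u_1$ with $a_1\notin Z^+$ such that the elements $u_2$ completing a good triple form a set of codimension at most $\kappa/2$. Suppose that $a'\in Z^+$ for all these $u_2$. Then $a_1^{a_2}\in a_1Z^+$ takes boundedly many values. It therefore equals a fixed $b\notin Z^+$ on a set of $u_2$ of codimension at most $\kappa/2$. On this set $a_2$, and hence $a^{u_2}$, stays in one left coset of $C(b)$. This contradicts Proposition \ref{prop:escape} and proves the claim.

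Fix a good triple with $a'\notin Z^+$, and let $S'$ be its set of common neighbors. Then $\codim S'=0$. The three vertices have the same label. So for each $j$, the elements $a_1^{g_j}$ and $a_2^{g_j}$ agree modulo $Z$ with elements that move $y$ by at most $4\tau$. The central factors cancel in the commutator, and so $a'$ moves each $g_jy$ by at most $16\tau$. By Lemma \ref{lem:simplex}(1) and \eqref{eq:edge}, it moves $ty'$ by $O(\tau)$ for all $t\in S'$. Also $a^{u_0t},a^{u_1t},a^{u_2t}\in W$ by \eqref{eq:edge}, so $(a')^t\in W$. Therefore
\[
(a')^{S'}\subset W(y',\tau).
\]
It follows that $W'=W(y',\tau)(Z\cap G)$ is large. Since $y'$ is within $D$ of $\sigma(t^{-1}\mathbf gy)$, Proposition \ref{prop:scale}(2) gives $\dim W'\leq\dim W-\eta/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:doubling}]
Let $K=|U^2|/|U|$. By \cite[Theorem 4.6]{Tao}, $U$ is covered by $(2K)^{O(1)}$ left translates of a $(2K)^{O(1)}$-approximate subgroup. Theorem \ref{thm:main} then gives $m(U)\leq(2K)^{O(1)}$.
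\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
For (1), let $K=|U^3|/|U|$. By \cite[Section 3]{Tao}, the set $A=(U\cup U^{-1}\cup\{1\})^3$ is a $(2K)^{O(1)}$-approximate subgroup. Theorem \ref{thm:main} gives an abelian $H$ with $[A:H]\leq(2K)^{O(1)}$, and we may assume $H=\langle A^2\cap H\rangle\leq P$. Replace $H$ by $H\cap H^h$ as long as some $h\in A$ lowers its rank. This happens at most $n$ times, and by \eqref{eq:index} the bound on $[A:H]$ remains polynomial. At the end $P$ commensurates $H$, so $H$ is finite. Thus $|U|\leq|A|\leq F(2K)^{O(1)}$.

For (2), let $H$ be the commensurated subgroup, and put $B_k=\{x\in H:\ell(x)\leq k\}$. These sets are finite, $|B_k|\to\infty$, and $|B_{4k}|=O(|B_k|)$. For $g\in P$, the subgroup $\{x\in H:x^g\in H\}$ has finite index in $H$, and conjugation preserves $\ell$. So $B_kg$ is covered by $O_g(1)$ left translates of $B_{k+O_g(1)}$. Let $U$ be the union of $B_k$ with a fixed finite generating set of $P$. Then $U^3$ is covered by boundedly many left translates of $B_{3k+O(1)}$, and so $|U^3|=O(|U|)$.
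\end{proof}

\section{Concluding remarks}

Our proof is by contradiction and gives no explicit value for $C$. Apart from bounded torsion, it uses three properties of $\Gamma$:
\begin{enumerate}
\item there are equivariant simplices that are Lipschitz in their vertices and parameters;
\item complexes mapped into $\Gamma$ project to a fixed Euclidean space with bounded fibers;
\item finitely generated abelian subgroups are undistorted.
\end{enumerate}
The first and third hold in every semihyperbolic group. We do not know a semihyperbolic group that fails the second or has unbounded torsion, and we do not know whether these two hypotheses can be removed.

Theorem \ref{thm:dichotomy} concerns triple products. It does not give the estimates for all powers that are known in hyperbolic groups and mapping class groups (\cite{DS,Kerr}), and in particular it does not prove uniform exponential growth. It suggests the following stronger statement.

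\begin{conj}
For $\Gamma$ as in Theorem \ref{thm:main}, there are $c,\epsilon>0$ such that $|U^k|\geq(c|U|)^{\epsilon k}$ for all $k\geq1$, whenever $U\subset\Gamma$ is finite and symmetric and $\langle U\rangle$ commensurates no infinite finitely generated abelian subgroup.
\end{conj}

\end{document}
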